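\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pblm}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{ex}{\textbf{Example}}
\newtheorem{rmk}[thm]{\textbf{Remark}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hb}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\q}{\mathfrak q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Soliton resolution on hyperbolic surfaces]{Soliton resolution for shifted wave equations on convex cocompact hyperbolic surfaces}
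\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the shifted wave equation with a polynomial nonlinearity on a convex cocompact hyperbolic surface. We prove that every global solution which is bounded in the energy space resolves into stationary solutions and radiation. No symmetry is assumed, and the Hausdorff dimension $\delta$ of the limit set is arbitrary. For defocusing powers, all solutions scatter if and only if $\delta\le1/2$. This describes large waves in the presence of a fractal trapped set, with no pressure condition.
\end{abstract}

\maketitle

\section{Introduction}
In $\R^d$, with $\Delta$ the positive Laplacian, the soliton resolution conjecture predicts that a bounded global solution of
$$\partial_t^2u+\Delta u=f(u)$$
splits, as $t\to\infty$, into a free wave and finitely many decoupled solitons. If there are no solitons, it predicts scattering. For radial solutions of the focusing energy-critical equation, it was proved by Duyckaerts-Kenig-Merle \cite{DKM} for $d=3$ and by Jendrej-Lawrie \cite{JL} for $d\ge4$. Jia-Liu-Xu \cite{JLX} treated radial defocusing waves with a potential. Without symmetry, Duyckaerts-Jia-Kenig-Merle \cite{DJKM} obtained the decomposition along a sequence of times. For recent work in $\R^3$, in which the profiles may vary with time, see \cite{CHS, CSR}.

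The same question makes sense on a manifold whose Laplacian has continuous spectrum $[\lambda_0,\infty)$. The analogue of the massless equation is then the \emph{shifted} equation, in which $\Delta-\lambda_0$ replaces $\Delta$.

\begin{pblm}[Large waves on manifolds]\label{pblm}
Does every bounded global solution of $\partial_t^2u+(\Delta-\lambda_0)u=f(u)$ resolve into solitons and radiation? For defocusing $f$, when do all solutions scatter?
\end{pblm}

On hyperbolic spaces, Shen-Staffilani \cite{SS} proved scattering for defocusing subcritical powers by a Morawetz inequality. Such inequalities come from convex functions, and closed geodesics obstruct them. The first large data scattering theorem for the energy-critical wave equation with trapping is due to Lafontaine-Laurent \cite{LL}. It concerns the exterior of two strictly convex obstacles satisfying a symmetry assumption. There is a single trapped ray in that setting, and their multiplier has the correct sign outside an arbitrarily small neighborhood of it.

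For linear equations, much larger trapped sets are understood. Burq-Guillarmou-Hassell \cite{BGH} and Han \cite{H} proved Strichartz and restriction estimates on convex cocompact hyperbolic manifolds under a pressure condition. On surfaces, the spectral gap of Bourgain-Dyatlov \cite{BD} led to estimates without this condition \cite{AGL, HSTZ}. This suggests the following question.
$$\text{Can Problem \ref{pblm} be solved when the trapped set is fractal?}$$
We answer it for polynomial $f$ on every convex cocompact hyperbolic surface. We know of no earlier scattering or soliton resolution theorem for large solutions of an undamped wave equation with such a trapped set.

\subsection*{Geometric setting}
Let $\Hb$ be the hyperbolic plane, with a base point $o$, and let $M=\Gamma\backslash\Hb$ be a noncompact convex cocompact surface, $\Gamma\ne\{\mathrm{Id}\}$. It is the union of its compact convex core $K$ and finitely many funnels. In a funnel the metric is $dr^2+\cosh^2r\,d\theta^2$, where $r$ is the distance to $K$ and $\theta\in\R/\ell\mathbb Z$. Let $\delta\in[0,1)$ be the Hausdorff dimension of the limit set of $\Gamma$. The trapped set has dimension $2\delta+1$, and the pressure condition is $\delta<1/2$.

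\begin{ex}
For a hyperbolic cylinder, $K$ is a closed geodesic and $\delta=0$. For a surface with three funnels, $K$ is a pair of pants, and $\delta$ takes all values in $(0,1)$ as the boundary lengths vary. A convex function which attains its minimum is then constant on the whole pair of pants.
\end{ex}

Put
$$L=\Delta-\tfrac14,\qquad P=(L_+)^{1/2},\qquad \q(u)=\int\Big(|\nabla u|^2-\tfrac14u^2\Big).$$
The spectrum of $L$ consists of an absolutely continuous part $[0,\infty)$, with spectral projection $\Pi$, and finitely many negative eigenvalues $-\kappa_i^2$. Their real orthonormal eigenfunctions satisfy $e_i=O(e^{-(1/2+\kappa_i)r})$. There is an eigenvalue if and only if $\delta>1/2$. See Borthwick \cite{B} for these facts.

The energy space $\E=\E(M)$ is the completion of $C_0^\infty(M;\R)$ in the norm
$$\|u\|_\E^2=\q(u)+\tfrac12\int_Ku^2.$$
We define $\E(\Hb)$ in the same way, with $K=\emptyset$. We shall see that $\E\subset L^b$ for all $2<b<\infty$, and that $\|Pu\|_{L^2}+\|u\|_{L^b}$ is an equivalent norm. We study
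\begin{equation}\label{eq:NLW}
\partial_t^2u+Lu=f(u),\qquad f\text{ a real polynomial},\quad f(0)=f'(0)=0.
\end{equation}
This equation is locally well-posed in $\E\times L^2$. A \emph{bounded solution} is a solution with $(u,\partial_tu)$ continuous and bounded from $[0,\infty)$ to $\E\times L^2$. A \emph{free wave} is a solution with $f=0$, and a \emph{stationary solution} is a $Q\in\E$ with $LQ=f(Q)$.

A soliton may stay near the core, or it may drift into a funnel, where $M$ looks like $\Hb$. For a covering map $\pi$, let $\pi_*$ denote summation over the fibers. A \emph{multi-soliton sequence} is a sequence
$$W_n=Q_0+\sum_{j=1}^N(\pi_{j,n})_*Q_{j,n},\qquad N\ge0,$$
with the following properties.
\begin{enumerate}[(i).]
\item $Q_0$ is a stationary solution on $M$, possibly zero.
\item $Q_{j,n}\in C_0^\infty(B(o,R_n))$ with $R_n\to\infty$, and $Q_{j,n}$ converges in $\E(\Hb)$ to a nonzero stationary solution $Q_j$ on $\Hb$.
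\item The Riemannian covering maps $\pi_{j,n}:\Hb\to M$ are injective on $B(o,R_n)$. The $N$ images of this ball are disjoint from each other and from $K$.
\end{enumerate}

Our main result is the following.

\begin{thm}[Soliton resolution]\label{thm:main}
Let $M$ be any convex cocompact hyperbolic surface and $u$ a bounded solution of \eqref{eq:NLW}. There is $z_+\in\Pi L^2(M;\C)$ with the following property. Every sequence $t_n\to\infty$ has a subsequence along which, for some multi-soliton sequence $W_n$ and all $2<b<\infty$,
\begin{equation}\label{eq:main}
\big\|\partial_tu(t_n)+iP\big(u(t_n)-W_n\big)-e^{it_nP}z_+\big\|_{L^2}+\|u(t_n)-W_n\|_{L^b}\to0.
\end{equation}
The number $N$ is bounded in terms of $M$, $f$ and $\sup_t\|u(t)\|_\E$.

Suppose in addition that $L$ has no zero resonance, that is, no nonzero $\phi\in\E$ solves $L\phi=0$. This holds if $\delta<1/2$. Then there is a finite energy free wave $u_+$, independent of the sequence, such that
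\begin{equation}\label{eq:main2}
\|u(t_n)-W_n-u_+(t_n)\|_\E+\|\partial_tu(t_n)-\partial_tu_+(t_n)\|_{L^2}\to0.
\end{equation}
\end{thm}

We say that $u$ \emph{scatters} if \eqref{eq:main} holds with $W_n=0$ for every sequence. In the absence of a zero resonance, this is scattering in the energy norm.

\begin{cor}[The defocusing equation]\label{cor}
Let $f(u)=-u^p$ with $p\ge3$ odd. Then every finite energy solution is global and bounded, and $N=0$ in Theorem \ref{thm:main}. Moreover:
\begin{enumerate}[(i).]
\item All solutions scatter if and only if $\delta\le1/2$.
\item If $L$ has exactly one eigenvalue, the stationary solutions are $0$ and $\pm Q$ for some $Q>0$. For each solution, \eqref{eq:main} holds along every sequence $t_n\to\infty$, with $W_n$ equal to a fixed one of these three.
\end{enumerate}
\end{cor}

By \cite{BMM}, case (ii) includes all surfaces with Euler characteristic $-1$ and $\delta>1/2$. We add some remarks on the method and its scope.

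\begin{rmk}[The rigidity argument]
The main step is to show that limits of translates of $u$ are stationary. These limits emit no radiation, and a Carleman estimate at null infinity shows that they are stationary on an open set. Unique continuation for general time-dependent potentials cannot be expected to carry this information into the core. We therefore prove that the limits are holomorphic in time. In imaginary time the equation is elliptic, and trapping is no longer an obstacle.
\end{rmk}

\begin{rmk}[Earlier techniques]
We define the radiation by a weak limit and use a double Duhamel formula, following Tao \cite{T}. The use of non-radiation for rigidity goes back to the channels of energy of \cite{DKM}. Unique continuation from a bifurcate null surface, and from null infinity, was developed by Ionescu-Klainerman \cite{IK} and Alexakis-Schlue-Shao \cite{ASS}. Our Lemma \ref{lemma:carleman} is a convexity estimate of Agmon-Nirenberg type \cite{AN}. Analyticity in time on attractors is due to Hale-Raugel \cite{HR}; see Bona-Li \cite{BL} for convolution equations. Joly-Laurent \cite{JoL1, JoL2} combined it with unique continuation to stabilize \emph{damped} waves, including cases of weak trapping.
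\end{rmk}

\begin{rmk}[What is not proved]
For focusing $f$, boundedness is an assumption. Outside the two cases $\delta\le1/2$ and (ii) of Corollary \ref{cor}, we do not show that the profiles $Q_j$ are independent of the subsequence. The analyticity of $f$ is essential to the proof. Dimension two is used through \cite{BD}, the form of the ends, and Sobolev embeddings.
\end{rmk}

\section{Proof of Theorem \ref{thm:main}}
The trapped set enters only through the following theorem on the resolvent $R(\lambda)=(L-\lambda^2)^{-1}$, initially defined for $\im\lambda$ large. The first two assertions are classical \cite{B}. The bound is Bourgain-Dyatlov \cite[Theorem 2]{BD}.

\begin{thm}\label{thm:BD}
The resolvent $R(\lambda):L^2_{\mathrm{comp}}(M)\to L^2_{\mathrm{loc}}(M)$ continues meromorphically to $\C$. It has no poles in $\R\setminus\{0\}$, and at most a simple pole at $0$. There are $\beta,C_0>0$ such that, for every $\varphi\in C_0^\infty(M)$,
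$$\|\varphi R(\lambda)\varphi\|_{L^2\to L^2}\le C_\varphi\quad\text{for }|\im\lambda|\le\beta,\ |\lambda|\ge C_0.$$
\end{thm}

Let $p\ge2$ be an integer with $p\ge\deg f$. Fix $m\in(3/2,2)$ with $m>2-2/p$, and put
$$\X=L^{m'}\cap L^{pm},\qquad m'=m/(m-1).$$
Since $m'<2m\le pm$, the map $f:\X\to L^m$ is a continuous polynomial, and
\begin{equation}\label{eq:f}
\|f(u)\|_{L^m}\le C(\|u\|_\X^2+\|u\|_\X^p).
\end{equation}

The letter $Y$ denotes a \emph{model surface}, namely $\Hb$ or a hyperbolic cylinder. On $Y$ we have $\Pi=\mathrm{Id}$, and we write $S(t)=\sin(tP)/P$. On a cylinder $r$ is the signed distance to the closed geodesic, and on $\Hb$ it is the distance to $o$. The letter $X$ denotes $M$ or a model surface. We identify each funnel of $M$ with the half $\{r>0\}$ of a cylinder. We fix a smooth function $\chi(r)$ equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. Positive constants $c,C,\beta$ may change from line to line.

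\subsection{Linear estimates}
On the models we sum the kernel over the group, as is done in \cite{BGH, H}. We then glue the cylinders to the core, as in \cite{AGL, HSTZ}.

\begin{lemma}\label{lemma:model}
Let $1<a<2<b<\infty$. There is $\beta>0$ such that $R_Y(\lambda):L^a\to L^b$ is holomorphic and uniformly bounded in $\im\lambda>-\beta$.
\end{lemma}
\begin{proof}
On $\Hb$, the kernel at distance $d$ is
$$\frac1{2\sqrt2\,\pi}\int_d^\infty\frac{e^{i\lambda s}\,ds}{\sqrt{\cosh s-\cosh d}}.$$
For $\im\lambda>-\beta\ge-1/4$, it is $O\big((1+\log_+\frac1d)e^{-(1/2-\beta)d}\big)$. On $Y=\Gamma_0\backslash\Hb$ we sum it over the trivial or cyclic group $\Gamma_0$. The terms with $d<1$ are handled by Young's inequality.

For $j\ge1$, let $T_j$ have kernel $\sum_{\gamma\in\Gamma_0}\one_{[j,j+1)}(d(x,\gamma y))$. Projection to the axis of $\Gamma_0$ shows that $O(j)$ terms are nonzero. Hence
$$\|T_j\|_{L^1\to L^\infty}\le Cj,\qquad\|T_j\|_{L^1\to L^2}=\|T_j\|_{L^2\to L^\infty}\le Cje^{j/2}.$$
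Also, $T_j$ is a function of $P$, namely the spherical transform of $\one_{[j,j+1)}$. The spherical functions are $O((1+d)e^{-d/2})$, so $\|T_j\|_{L^2\to L^2}\le Cje^{j/2}$. Interpolating these four bounds gives $\|T_j\|_{L^a\to L^b}\le Cje^{(1/2-\eta)j}$ for some $\eta>0$. The sum over $j$ converges if $\beta<\eta$.
\end{proof}

\begin{prop}\label{prop:dE}
Let $1<a<2<b<\infty$. On $X$, the spectral density of $P$ on the range of $\Pi$,
$$dE(\lambda)=\frac{\lambda}{\pi i}\big(R(\lambda)-R(-\lambda)\big):L^a\to L^b,$$
is even, holomorphic and polynomially bounded in a strip $|\im\lambda|\le\beta$. On a model surface, $dE(\lambda)/\lambda$ is also holomorphic there.
\end{prop}
\begin{proof}
By Lemma \ref{lemma:model}, only $X=M$ needs proof. Let $R_0$ be the resolvent on the disjoint union of the cylinders, and let $\one_\infty$ be the indicator of $\{r\ge3\}$. Put
$$A=1-\one_\infty-[L,\chi]R_0\one_\infty.$$
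For large $\im\lambda$, applying $L-\lambda^2$ shows that $R=\chi R_0\one_\infty+RA$. Insert the transpose of this identity into its own right side. With $\varphi\in C_0^\infty(M)$ equal to $1$ on $\{r\le3\}$, we get
$$R=\chi R_0\one_\infty+\one_\infty R_0\chi A+A^t(\varphi R\varphi)A.$$
The function $R_0\one_\infty F$ solves the homogeneous equation near the support of $\nabla\chi$. By Lemma \ref{lemma:model} and elliptic estimates, $A:L^a\to L^a(r\le3)$ is therefore holomorphic and polynomially bounded in a strip. So is $A^t:L^b(r\le3)\to L^b$, by duality.

Theorem \ref{thm:BD} and elliptic estimates give a polynomial bound for $\varphi R\varphi:H^{-1}\to H^1$ when $|\lambda|$ is large, hence for $\varphi R\varphi:L^a\to L^b$. In a sufficiently narrow strip the only possible pole is $0$, and it is removable in $dE$.
\end{proof}

On $M$, choose a real polynomial $\varpi$ such that $\psi(s)=1-\varpi(s)e^{-s}$ vanishes at $0$ and at all eigenvalues of $L$. On a model surface take $\psi=1$. Put $S_\psi(t)=\psi(L)\Pi\sin(tP)/P$.

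\begin{prop}\label{prop:decay}
On $X$, the map $t\mapsto S_\psi(t)$ is norm continuous with values in the operators $L^m\to\X$. Moreover,
\begin{align}
\|S_\psi(t)\|_{L^m\to\X}&\le Ce^{-c|t|},\label{eq:d1}\\
|\ip{\cos(tP)\Pi F}{G}|&\le Ce^{-c|t|}\|F\|_{W^{1,m}}\|G\|_{W^{1,m}},\label{eq:d2}\\
\|\cos(tP)\Pi\varphi\|_{L^{m'}}+\|P\sin(tP)\varphi\|_{L^{m'}}&\le C_\varphi e^{-c|t|}\quad\text{for }\varphi\in C_0^\infty.\label{eq:d3}
\end{align}
\end{prop}
\begin{proof}
Let $t\ge0$, and let $\mu_t(\lambda)$ be one of $\psi(\lambda^2)\sin(t\lambda)/\lambda$, $\cos(t\lambda)$ and $\lambda\sin(t\lambda)$. For $0<\eps\le1$,
$$\mu_t(P)\Pi e^{-\eps P^2}=\frac12\int_\R\mu_t(\lambda)e^{-\eps\lambda^2}dE(\lambda)\,d\lambda.$$
By parity, we may replace the sine or cosine by a constant multiple of $e^{it\lambda}$. The integrand remains holomorphic. Moving the contour to $\im\lambda=\beta$ bounds the norm from $L^m$ to $\X$ by $C\eps^{-C}e^{-\beta t}$.

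The remainder $\mu_t(P)\Pi(1-e^{-\eps P^2})$ is estimated by Sobolev embedding. We have $L^m\subset H^{-s_1}$ and $H^{s_2}\subset\X$, where $s_1=2/m-1$ and $s_2=1-2/(pm)$. Our choice of $m$ gives $s_1+s_2<1$. The first multiplier is $O((1+t)/(1+|\lambda|))$, so its remainder has norm $O((1+t)\eps^\alpha)$ for some $\alpha>0$. The same margin gives norm continuity.

For \eqref{eq:d2} we use $W^{1,m}\subset H^{2-2/m}$, and for \eqref{eq:d3} the smoothness of $\varphi$. In both cases the remainder is $O(\eps^\alpha)$. Finally, take $\eps=e^{-c't}$ with $c'$ small.
\end{proof}

\subsection{The energy space}
The vector field $\tanh r\,\nabla r$ vanishes on $K$ and has divergence $1$ in the funnels. Integration by parts gives
\begin{equation}\label{eq:gs}
\|u\|_\E^2=\int\Big(\big|\nabla u+\tfrac12u\tanh r\,\nabla r\big|^2+\frac{u^2}{4\cosh^2r}\Big).
\end{equation}
This holds on $M$ and on cylinders. It also holds on $\Hb$ if the distance to a geodesic replaces $r$. Thus $\E\subset H^1_{\mathrm{loc}}$, and multiplication by $\chi$ maps $\E(M)$ boundedly to the energy spaces of the cylinders.

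Letting $\lambda=i\eps\to0$ in Lemma \ref{lemma:model} shows that $\|u\|_{L^b}^2\le C\q(u)$ on $Y$, and that $R_Y(0)$ maps $L^m$ to $\E(Y)$. Hence $\E(X)\subset L^b$ for all $2<b<\infty$. In particular, $f:\E\to L^2$ is Lipschitz on bounded sets. Since the wave group of $L+\frac12\one_K$ is unitary on $\E\times L^2$, local well-posedness follows. We record four further consequences.
\begin{enumerate}[(E1).]
\item If $u$ is bounded in $\E$, then $f(u)$ is bounded in $W^{1,m}$ and in every $L^a$, $1<a<\infty$. Indeed, \eqref{eq:gs} gives $|\nabla u|\le g+|u|$ with $\|g\|_{L^2}\le\|u\|_\E$, and $f'(u)$ is bounded in every $L^b$, $2<b<\infty$.
\item If $u_n$ is bounded in $\E(M)$ and $\sup_x\|u_n\|_{L^2(B(x,1))}\to0$, then $u_n\to0$ in every $L^b$, $2<b<\infty$. To see this, cover $M$ by unit balls $B_i$ with bounded overlap and take $2<b_0<b$. The gradient bound in (E1) shows that $\sum_i\|u_n\|_{H^1(B_i)}^{b_0}$ is bounded, while $\sup_i\|u_n\|_{L^b(B_i)}\to0$ by interpolation.
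\item A finite energy free wave on $Y$ tends to $0$ in $L^{m'}$. This follows from \eqref{eq:d1}, \eqref{eq:d3} and density.
\item Each $e_i$ lies in $L^a$ for some $a<2$. So $P$ extends boundedly to $\E\to L^2$, with
\begin{equation}\label{eq:Pq}
\|Pu\|_{L^2}^2=\q(u)+\sum_i\kappa_i^2\ip u{e_i}^2,\qquad\|u\|_\E^2\le\|Pu\|_{L^2}^2+\tfrac12\|u\|_{L^2(K)}^2.
\end{equation}
\end{enumerate}

From now on, $u$ is a bounded solution on $M$. The function $z=\Pi\partial_tu+iPu$ is bounded in $L^2$ and satisfies
\begin{equation}\label{eq:z}
z(t)=e^{itP}z(0)+\int_0^te^{i(t-s)P}\Pi f(u(s))\,ds.
\end{equation}

\subsection{Limit solutions}
Let $t_n\to\infty$. We consider two cases. Either $X=M$ and $\pi_n=\mathrm{Id}$, or $X=\Hb$ and $\pi_n:\Hb\to M$ are covering maps with $r(\pi_n(o))\to\infty$. In the second case the injectivity radius at $\pi_n(o)$ tends to infinity, and we may assume that these points lie in one funnel.

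By the Arzel\`a-Ascoli theorem, a subsequence of $u(t_n+t,\pi_n\,\cdot)$ converges in $C_{\mathrm{loc}}(\R;L^b_{\mathrm{loc}}(X))$ for all $b<\infty$. We call the limit $U$ a \emph{limit solution}. It solves \eqref{eq:NLW} on $\R\times X$, and the time derivatives converge weakly in $L^2_{\mathrm{loc}}$ at each time. Uniformly in $t$, we have $U(t)\in L^b\cap H^1_{\mathrm{loc}}$ for $2<b<\infty$, and $\partial_tU(t)\in L^2$. By interpolation, $U:\R\to\X$ is bounded and continuous.

We attach to $U$ a model surface $Y$ and functions $\tilde U,G$ on $\R\times Y$.
\begin{itemize}
\item If $X=\Hb$, then $Y=\Hb$, $\tilde U=U$ and $G=f(U)$.
\item If $X=M$, we choose a funnel and let $Y$ be its cylinder. We put $\tilde U=\chi U$ and $G=\chi f(U)+[L,\chi]U$ in this funnel, and extend both by zero.
\end{itemize}
In both cases $G$ is bounded in $L^m$, and $(\tilde U,G)=(U,f(U))$ for $r\ge2$. The energy bound on $u$ passes to the limit in the form
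\begin{equation}\label{eq:dual}
|\ip{\tilde U(t)}{L\varphi}|\le C\|\varphi\|_{\E(Y)}\quad\text{for }\varphi\in C_0^\infty(Y).
\end{equation}

\begin{lemma}\label{lemma:duhamel}
Every limit solution satisfies
\begin{equation}\label{eq:two}
\tilde U(t)=\int_0^\infty S(s)G(t-s)\,ds=\int_0^\infty S(s)G(t+s)\,ds.
\end{equation}
If $X=M$, then also
\begin{equation}\label{eq:one}
\psi(L)U(t)=\int_0^\infty S_\psi(s)f(U(t-s))\,ds.
\end{equation}
\end{lemma}
\begin{proof}
On the cylinder of the relevant funnel, $\tilde u=\chi u$ has bounded energy. It solves $(\partial_t^2+L)\tilde u=g$, where $g=\chi f(u)+[L,\chi]u$ is bounded in $L^m\cap L^2$. Let $\phi_T$ be the free wave with the same data as $\tilde u$ at time $T$. For $0\le t\le T$,
$$\tilde u(t)=\phi_0(t)+\int_0^tS(s)g(t-s)\,ds=\phi_T(t)+\int_0^{T-t}S(s)g(t+s)\,ds.$$
Along a sequence $T\to\infty$, the waves $\phi_T$ converge weakly to a finite energy free wave $\phi_\infty$. By \eqref{eq:d1}, the second formula then holds with $T=\infty$.

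Replace $t$ by $t_n+t$. The free waves disappear in the limit by (E3). If $X=M$, we test against $\varphi\in C_0^\infty$, and \eqref{eq:two} follows from \eqref{eq:d1} and dominated convergence. If $X=\Hb$, take covering maps $\tilde\pi_n$ of the cylinder which agree with $\pi_n$ near $o$, and test against $\tilde\pi_{n*}\varphi$. We have $S(s)\tilde\pi_{n*}\varphi=\tilde\pi_{n*}S_\Hb(s)\varphi$, and $S_\Hb(s)\varphi$ has compact support. So the same argument applies.

For \eqref{eq:one}, note that $\varpi(L)e^{-L}$ is bounded on $L^a$ for $1<a<\infty$, by the analyticity of the heat semigroup. Thus $\psi(L)\varphi\in L^m$ for $\varphi\in C_0^\infty$. Since $\psi$ vanishes at $0$ and at the eigenvalues,
$$\ip u{\psi(L)\varphi}=\ip{Pu}{P^{-1}\psi(L)\varphi},\qquad P^{-1}\psi(L)\varphi\in\Pi L^2.$$
Insert the imaginary part of \eqref{eq:z} at time $t_n+t$. The first term tends to zero by the Riemann-Lebesgue lemma. The second converges to the right side of \eqref{eq:one}, tested against $\varphi$, by \eqref{eq:d1}.
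\end{proof}

\subsection{Analyticity in time}
\begin{prop}\label{prop:analytic}
Every limit solution extends to a bounded holomorphic map from a strip $\{|\im t|<\eta\}$ to the complexification of $\X$. The extension solves \eqref{eq:NLW}, and $U(t)$ is bounded in the H\"older space $C^{1/2}(X)$, uniformly in this strip.
\end{prop}
\begin{proof}
Put $\Phi(U)=(U,f(U))$. We claim that
\begin{equation}\label{eq:conv}
U=\mathcal N*\Phi(U),\qquad\mathcal N\in L^1\big(\R;\mathcal L(\X\times L^m,\X)\big),
\end{equation}
where $\mathcal L$ denotes bounded operators with the norm topology. On $\Hb$ this is \eqref{eq:two}.

On $M$, write $U=\psi(L)U+\Theta U$ with $\Theta=\varpi(L)e^{-L}$. The first part is given by \eqref{eq:one}. By heat kernel bounds, $\Theta:L^m\to\X$ and $L\Theta:\X\to\X$ are bounded. The equation gives $(1-\partial_t^2)\Theta U=(1+L)\Theta U-\Theta f(U)$. Since $\Theta U$ is bounded,
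$$\Theta U=\tfrac12e^{-|t|}*\big((1+L)\Theta U-\Theta f(U)\big).$$
This proves \eqref{eq:conv}.

Let $\gamma_\eps(t)=(\pi\eps^2)^{-1/2}e^{-t^2/\eps^2}$ and $A=\sup_t\|U(t)\|_\X$. The function $\gamma_\eps*U$ is entire, and its norm is at most $3A$ for $|\im t|\le\eps$. By \eqref{eq:conv}, $U$ is a fixed point of
$$w\mapsto\gamma_\eps*U+(\mathcal N-\gamma_\eps*\mathcal N)*\Phi(w).$$
As $\eps\to0$, we have $\|\mathcal N-\gamma_\eps*\mathcal N\|_{L^1}\to0$. For small $\eps$, this map is therefore a contraction on the ball of radius $3A+1$ in each of two spaces: the bounded holomorphic $\X$-valued functions on $|\im t|<\eps$, and the bounded continuous ones on $\R$. By uniqueness in the second space, the holomorphic fixed point extends $U$.

The equation extends to the strip by the identity theorem. For $|\im t|<\eps/2$, Cauchy's estimates show that $LU=f(U)-\partial_t^2U$ is uniformly bounded in $L^m$ on unit balls. The H\"older bound follows from elliptic regularity and the local embedding $W^{2,m}\subset C^{1/2}$.
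\end{proof}

\subsection{Decay outside a cone}
A limit solution need not be localized uniformly in time. The next lemma gives the localization that we need.

\begin{lemma}\label{lemma:cone}
For every limit solution there are $R\ge2$ and $0<\sigma\le1/2$ such that
$$|U|\le Ce^{-2\sigma r}\quad\text{on }\Omega=\{r>|t|+R\}\subset\R\times Y.$$
\end{lemma}
\begin{proof}
Let $\mu(t,\rho)$ be the $\X$ norm of $\tilde U(t)$ on $\{r>\rho\}$, and let $\nu(t,\rho)$ be the $L^m$ norm of $G(t)$ on this set. Both are bounded, and $\nu\le C\mu^2$ for $\rho\ge2$ by \eqref{eq:f}. With $c$ as in \eqref{eq:d1}, put
$$\eps(\rho)=\int_0^\infty e^{-cs}\big(\nu(s,\rho-s)+\nu(-s,\rho-s)\big)\,ds.$$
This decreases to $0$ as $\rho\to\infty$. For $t\ge0$ and $\rho\ge2$, the first formula in \eqref{eq:two} and finite speed of propagation give
$$\mu(t,t+\rho)\le Ce^{-ct}\eps(\rho)+C\int_0^te^{-c(t-s)}\mu(s,s+\rho)^2\,ds.$$
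The second formula gives the corresponding inequality for $t\le0$. For large $\rho$, a continuity argument applied to $e^{c|t|}\mu(t,|t|+\rho)$ yields
\begin{equation}\label{eq:mu}
\mu(t,|t|+\rho)\le2C\eps(\rho)e^{-c|t|}\quad\text{for all }t\in\R.
\end{equation}

Split the integral defining $\eps(2\rho)$ at $s=\rho/2$. For $s\le\rho/2$ we have $2\rho-s\ge s+\rho$, so \eqref{eq:mu} gives
$$\eps(2\rho)\le C\eps(\rho)^2+Ce^{-c\rho/2}.$$
Thus $\eps_1(\rho)=\eps(\rho)+e^{-c\rho/4}$ satisfies $\eps_1(2\rho)\le C_1\eps_1(\rho)^2$. Iterating from a point where $C_1\eps_1\le1/2$, and using monotonicity, we find that $\eps_1$ decays exponentially.

So the left side of \eqref{eq:mu} decays exponentially in $|t|+\rho$. Interpolation with the H\"older bound of Proposition \ref{prop:analytic} gives the pointwise estimate.
\end{proof}

\subsection{Limit solutions are stationary}
We need two estimates in the plane whose constants do not depend on the size of the potential.

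\begin{lemma}\label{lemma:carleman}
Let $0<x_1<x_0\le1/2$. Let $\omega(x,y)$ be Lipschitz on $\{x<x_0\}$, with $\partial_x\omega\ge0$. Let $w\in H^1(\{x<x_0\})$ be supported in $\{|y|\le x\}$, and suppose that
$$g=(\partial_x^2-\partial_y^2-\omega)w\in L^2.$$
Then, with $C$ independent of $\omega$,
\begin{equation}\label{eq:cacc}
\|\partial_xw\|_{L^2(x<x_1)}\le C(\|w\|_{L^2}+\|g\|_{L^2}).
\end{equation}
If $w$ vanishes near $x=x_0$, then for $\vartheta(x)=(x-1)^2/2$ and $\tau>0$,
\begin{equation}\label{eq:carl}
\tau^{3/2}\|e^{\tau\vartheta}w\|_{L^2}\le\|e^{\tau\vartheta}g\|_{L^2}.
\end{equation}
\end{lemma}
\begin{proof}
By mollification, decreasing $x_0$ slightly if necessary, we may assume that $w$ is smooth. We may also assume that it is real. Regard it as a function of $x$ with values in $L^2(dy)$. Then $w''=\mathcal Aw+g$, where $\mathcal A=\partial_y^2+\omega$ is symmetric.

The quantity $I=\|w'\|^2-\ip{\mathcal Aw}w$ vanishes for very negative $x$, and
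$$I'=2\ip g{w'}-\ip{(\partial_x\omega)w}w\le2\|g\|\|w'\|.$$
Moreover,
$$\tfrac12(\|w\|^2)''=2\|w'\|^2-I+\ip gw.$$
Multiply the last identity by $(x_0-x)^2$ and integrate over $x<x_0$. This gives
$$2\int(x_0-x)^2\|w'\|^2\le\int\|w\|^2+\frac23\int(x_0-x)^3\|g\|\|w'\|+C\int\|g\|\|w\|.$$
Now \eqref{eq:cacc} follows from the Cauchy-Schwarz inequality.

For \eqref{eq:carl}, put $Z=e^{\tau\vartheta}w$. Then
$$e^{\tau\vartheta}g=\big(Z''+\tau^2\vartheta'^2Z-\mathcal AZ\big)-\tau\big(2\vartheta'Z'+Z\big).$$
Square, integrate over the plane, and keep only the cross term. Integration by parts gives
$$\iint e^{2\tau\vartheta}g^2\ge\iint\Big(4\tau(\partial_xZ)^2+4\tau^3\vartheta'^2Z^2-2\tau\vartheta'(\partial_x\omega)Z^2\Big).$$
Since $\vartheta'\le-1/2$, the right side is at least $\tau^3\iint Z^2$.
\end{proof}

\begin{prop}\label{prop:rigid}
Every limit solution is independent of $t$.
\end{prop}
\begin{proof}
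Fix $0<h\le1$ and put $v(t)=U(t+h)-U(t)$. Then $v$ is bounded in $L^2$, and
$$(\partial_t^2+L)v=Vv,\qquad V(t)=\int_0^1f'\big(U(t)+sv(t)\big)\,ds.$$
After increasing $R$, Lemma \ref{lemma:cone} gives $|V|\le Ce^{-2\sigma r}$ on $\Omega$.

For $r>2$ the metric is $dr^2+J^2d\theta^2$, where $J=\cosh r$ on a cylinder and $J=\sinh r$ on $\Hb$. In these two cases respectively,
$$J^{1/2}LJ^{-1/2}=-\partial_r^2+J^{-2}\big(-\partial_\theta^2\pm\tfrac14\big).$$
Thus $w=J^{1/2}v$ is bounded in $L^2(dr\,d\theta)$, uniformly in $t$. Its Fourier coefficients in $\theta$, indexed by the frequency $k$, solve
$$(\partial_t^2-\partial_r^2)w_k=H_k:=(V_1w)_k-k^2J^{-2}w_k\quad\text{in }\Omega.$$
Here $V_1=V\mp\frac14J^{-2}=O(e^{-2\sigma r})$, and so $H_k\in L^1(\Omega;dr\,dt)$.

\smallskip
\emph{Step 1. There is no radiation.} Let $\tilde v$ and $G_h$ be the differences of $\tilde U$ and $G$ between the times $t+h$ and $t$. For $\phi$ smooth, with compact support at each time, put
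$$\mathcal B(\phi;t)=\ip{\partial_t\tilde v(t)}{\partial_t\phi(t)}+\ip{\tilde v(t)}{L\phi(t)}.$$
The pairing is extended bilinearly to complex functions. By \eqref{eq:dual}, $|\mathcal B(\phi;t)|$ is at most a constant times the energy norm of $\phi$ at time $t$. If $\phi$ is a free wave, then \eqref{eq:two} and its time derivative give
$$\mathcal B(\phi;t)=\int_{-\infty}^t\ip{G_h(s)}{\partial_s\phi(s)}\,ds=-\int_t^\infty\ip{G_h(s)}{\partial_s\phi(s)}\,ds.$$
The integrand decays exponentially by \eqref{eq:d3}. Hence $\mathcal B(\phi;t)\to0$ as $t\to\pm\infty$.

Now take $\phi=J^{-1/2}e^{-ik\theta}\varphi(r-t)$ for $t\ge0$, with $\varphi\in C_0^\infty((R,\infty))$. Then $(\partial_t^2+L)\phi$ is $O(e^{-2t})$ in $L^2$. For $t\ge T$, this function differs by $O(e^{-2T})$ in the energy norm from the free wave with the same data at time $T$. So again $\mathcal B(\phi;t)\to0$. Computing the pairing, we obtain
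\begin{equation}\label{eq:norad}
\int(\partial_r-\partial_t)w_k(t,r)\,\varphi'(r-t)\,dr\to0\quad\text{as }t\to+\infty.
\end{equation}

By d'Alembert's formula, $w_k=w_k^0+\alpha_-(r-t)+\alpha_+(r+t)$ in $\Omega$, where
$$w_k^0(t,r)=-\frac12\iint_{r'-r>|t'-t|}H_k(t',r')\,dr'\,dt'.$$
Since $H_k$ is integrable, $w_k^0$ also satisfies \eqref{eq:norad}. Therefore $\int\alpha_-'\varphi'=0$ for all $\varphi$, that is, $\alpha_-''=0$. Negative times give $\alpha_+''=0$ in the same way. So $w_k-w_k^0$ is an affine function of $(t,r)$. For each $t$, we have $w_k(t)\in L^2$ and $w_k^0(t,r)\to0$ as $r\to\infty$. It follows that
\begin{equation}\label{eq:w0}
w_k=w_k^0\quad\text{in }\Omega.
\end{equation}

\emph{Step 2. Vanishing on an open set.} Introduce the coordinates
$$x=e^{-\sigma r}\cosh\sigma t,\qquad y=e^{-\sigma r}\sinh\sigma t.$$
Then $x^2-y^2=e^{-2\sigma r}$, and
$$\partial_r^2-\partial_t^2=\sigma^2e^{-2\sigma r}(\partial_x^2-\partial_y^2),\qquad dx\,dy=\sigma^2e^{-2\sigma r}\,dr\,dt.$$
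The image of $\Omega$ contains the triangle $\mathcal T=\{|y|<x<x_0\}$, where $x_0=\frac12e^{-\sigma R}$. On $\mathcal T$ the equation becomes
\begin{equation}\label{eq:kruskal}
(\partial_x^2-\partial_y^2-k^2\omega)w_k=g_k,\qquad\omega=\sigma^{-2}e^{2\sigma r}J^{-2},\quad g=-\sigma^{-2}e^{2\sigma r}V_1w.
\end{equation}
We have $|g|\le C|w|$ and $w\in L^2(dx\,dy\,d\theta)$.

Extend $w$, $g$ and $\omega$ by zero to the rest of $\{x<x_0\}$. In the new coordinates, \eqref{eq:w0} is Duhamel's formula for \eqref{eq:kruskal}, with $x$ as time and zero data at $x=0$. Hence \eqref{eq:kruskal} holds on all of $\{x<x_0\}$, and $w_k\in H^1$ there.

On $\mathcal T$, the function $\omega$ is $(x^2-y^2)^{1/\sigma-1}$ times a Lipschitz function. Its extension is Lipschitz because $\sigma\le1/2$. It decreases with $r$, since $J'/J\ge\tanh2>\sigma$. Thus $\partial_x\omega\ge0$, and Lemma \ref{lemma:carleman} applies to $k^2\omega$, uniformly in $k$.

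Let $\zeta(x)$ be smooth, equal to $1$ for $x\le x_0/2$ and to $0$ for $x\ge3x_0/4$. Apply \eqref{eq:carl} to $\zeta w_k$, bound the commutator by \eqref{eq:cacc}, and sum the squares over $k$. Since $\vartheta$ is decreasing, we get
$$\tau^{3/2}\|e^{\tau\vartheta}\zeta w\|_{L^2}\le C\|e^{\tau\vartheta}\zeta w\|_{L^2}+Ce^{\tau\vartheta(x_0/2)}\|w\|_{L^2}.$$
Letting $\tau\to\infty$ gives $w=0$ for $x<x_0/2$. So $v$ vanishes on a nonempty open subset of $\R\times X$.

\smallskip
\emph{Step 3. Imaginary time.} By Proposition \ref{prop:analytic}, there is a nonempty open set $\mathcal O\subset X$ on which $v(t)$ vanishes for all $|\im t|<\eta$. Fix $t_0\in\R$ and put $\hat v(s)=v(t_0+is)$. This function solves the elliptic equation
$$\big(-\partial_s^2+L-V(t_0+is)\big)\hat v=0\quad\text{on }(-\eta,\eta)\times X.$$
The potential is bounded, and $\hat v=0$ on $(-\eta,\eta)\times\mathcal O$. By Aronszajn's unique continuation theorem \cite{A}, a solution of such an equation on a connected manifold which vanishes on an open set is zero. Hence $v(t_0)=0$. Since $t_0$ and $h$ are arbitrary, $U$ is independent of $t$.
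\end{proof}

A limit solution $Q$ on $M$ belongs to $\E(M)$, as a weak limit. On $\Hb$, \eqref{eq:two} gives $Q=R_\Hb(0)f(Q)\in\E(\Hb)$. So limit solutions are stationary solutions in the sense of the introduction. By Lemma \ref{lemma:model} and \eqref{eq:f}, there is $c_0>0$ such that
\begin{equation}\label{eq:lower}
\|Q\|_\X\ge c_0\quad\text{for every nonzero limit solution $Q$ on }\Hb.
\end{equation}

\subsection{The decomposition}
Let $t_n\to\infty$. We pass to subsequences without changing notation.

\smallskip
\emph{The solitons.} Let $Q_0$ be a limit solution on $M$ along $t_n$. Suppose that $Q_1,\dots,Q_N$ have been found, as limit solutions along maps $\pi_{j,n}$ whose centers $\pi_{j,n}(o)$ diverge from each other. Form $W_n$ as in the introduction, with $R_n\to\infty$ slowly. Then $W_n$ is bounded in $\E$.

If $\sup_x\|u(t_n)-W_n\|_{L^2(B(x,1))}$ does not tend to zero, choose points $x_n$ at which this norm stays bounded below. They diverge from $K$ and from the previous centers, so they produce a nonzero limit solution $Q_{N+1}$ on $\Hb$. By Fatou's lemma,
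$$\sum_{j\ge1}\|Q_j\|_{L^b}^b\le\sup_t\|u(t)\|_{L^b}^b\quad\text{for }b=m'\text{ and }b=pm.$$
In view of \eqref{eq:lower}, the process stops after a bounded number of steps. Then (E2) gives
\begin{equation}\label{eq:Lb}
\|u(t_n)-W_n\|_{L^b}\to0\quad\text{for }2<b<\infty.
\end{equation}

Proposition \ref{prop:rigid} and (E2) also show that $u(t_n+s)-u(t_n)\to0$ in these spaces, for each fixed $s$. Writing $F=f(u)$, we conclude that
\begin{equation}\label{eq:F}
F(t_n+s)-f(Q_0)-\sum_{j=1}^N(\pi_{j,n})_*f(Q_{j,n})\to0\quad\text{in }L^2.
\end{equation}

\emph{The radiation.} Regard $\Pi L^2(M;\C)$ as a real Hilbert space, with inner product $(\cdot,\cdot)$. By \eqref{eq:z},
$$Z(t):=e^{-itP}z(t)=z(0)+\int_0^ta(s)\,ds,\qquad a(s)=e^{-isP}\Pi F(s).$$
By \eqref{eq:d2} and (E1),
\begin{equation}\label{eq:aa}
(a(s),a(s'))=\ip{\cos((s-s')P)\Pi F(s)}{F(s')}=O(e^{-c|s-s'|}).
\end{equation}

Let $\mathcal D$ be the real span of the vectors $e^{-i\tau P}\Pi\varphi$, with $\tau\in\R$ and $\varphi\in C_0^\infty(M;\R)$. It is dense. Indeed, if $z_1+iz_2$ is orthogonal to $\mathcal D$, then $\cos(\tau P)z_1=\sin(\tau P)z_2$ for all $\tau$, and this forces $z_1=z_2=0$. By \eqref{eq:d2}, the pairing of $a(s)$ with an element of $\mathcal D$ is integrable in $s$. Since $Z$ is bounded, it converges weakly to some $z_+$ as $t\to\infty$. This limit does not depend on $t_n$.

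We now compute the distance to this limit. By weak convergence and \eqref{eq:aa},
\begin{align*}
\|Z(t)-z_+\|^2&=\big(Z(t)-z_+,Z(t)-Z(0)\big)+o(1)\\
&=-\int_0^\infty\!\!\int_0^t\ip{\cos((s+s')P)\Pi F(t+s)}{F(t-s')}\,ds'\,ds+o(1).
\end{align*}
Take $t=t_n$. The operator $\cos(\tau P)\Pi$ differs from the wave propagator $\cos(\tau\sqrt L)$ by a combination of the projections onto the $e_i$. Use \eqref{eq:F}, approximate each $f(Q_j)$ in $L^2$ by compactly supported functions, and apply finite speed of propagation. For fixed $s$ and $s'$, the integrand converges to $\sum_{j=0}^Nk_j(s+s')$, where
$$k_j(\tau)=\ip{\cos(\tau P)\Pi f(Q_j)}{f(Q_j)}.$$
Here and below, expressions involving $Q_j$ are computed on $M$ for $j=0$ and on $\Hb$ for $j\ge1$.

Each $k_j$ decays exponentially, by \eqref{eq:d2}. Since $\Pi f(Q_j)=P(PQ_j)$, the spectral theorem gives
$$-\int_0^\infty\tau k_j(\tau)\,d\tau=\lim_{\eps\to0}\Big\langle\frac{P^2(P^2-\eps^2)}{(P^2+\eps^2)^2}PQ_j,PQ_j\Big\rangle=\|PQ_j\|_{L^2}^2.$$
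By dominated convergence,
\begin{equation}\label{eq:norm}
\|z(t_n)-e^{it_nP}z_+\|_{L^2}^2\to\mathcal I:=\sum_{j=0}^N\|PQ_j\|_{L^2}^2.
\end{equation}

Next we claim that
\begin{equation}\label{eq:three}
\|PW_n\|_{L^2}^2\to\mathcal I,\qquad\ip{Pu(t_n)}{PW_n}\to\mathcal I,\qquad(e^{it_nP}z_+,iPW_n)\to0.
\end{equation}
Up to an arbitrarily small error in $\E$, we may replace $Q_0$ and each $Q_{j,n}$ in $W_n$ by fixed functions in $C_0^\infty$. The first two limits then follow from \eqref{eq:Pq} and the local convergence which defines the $Q_j$. For the third, we may also replace $z_+$ by some $e^{-i\tau P}\Pi\varphi$. The pairing becomes $\ip{P\sin((t_n-\tau)P)\varphi}{W_n}$. It tends to zero by \eqref{eq:d3}, because the modified $W_n$ is bounded in $L^m$.

Expanding the square and using \eqref{eq:norm} and \eqref{eq:three}, we obtain
$$\|z(t_n)-e^{it_nP}z_+-iPW_n\|_{L^2}^2\to\mathcal I-2\mathcal I+\mathcal I=0.$$
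Finally, $\partial_tu(t_n)\to0$ weakly by Proposition \ref{prop:rigid}. As $1-\Pi$ has finite rank, $(1-\Pi)\partial_tu(t_n)\to0$ in $L^2$. Together with \eqref{eq:Lb}, this proves \eqref{eq:main}.

\smallskip
\emph{The case of no zero resonance.} Let $\E_c\subset\E$ be the annihilator of the $e_i$. If $\phi\in\E_c$ and $P\phi=0$, then $L\phi=0$ by \eqref{eq:Pq}, so $\phi=0$. The restriction $\E\to L^2(K)$ is compact, so \eqref{eq:Pq} shows that $P$ is bounded below on $\E_c$. Its range is dense in $\Pi L^2$. Hence $P:\E_c\to\Pi L^2$ is an isomorphism, and
$$\partial_tu_++iPu_+=e^{itP}z_+$$
defines a finite energy free wave with values in $\E_c$. By the Riemann-Lebesgue lemma, $u_+(t)\to0$ weakly in $\E$. Thus $u(t_n)-W_n-u_+(t_n)\to0$ in $L^2(K)$, and \eqref{eq:main2} follows from \eqref{eq:main} and \eqref{eq:Pq}.

If $\delta<1/2$, then $L\ge0$ and $R(\lambda)$ has no pole at $0$, by the Patterson-Sullivan theory \cite{B}. Letting $\lambda=i\eps\to0$ gives $\|\phi\|_{L^2(K)}^2\le C\q(\phi)$. So there is no zero resonance. This completes the proof of Theorem \ref{thm:main}.\qed

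\subsection{Proof of Corollary \ref{cor}}
The conserved energy is $\frac12\|\partial_tu\|_{L^2}^2+\mathcal V(u)$, where
$$\mathcal V(u)=\frac12\|u\|_\E^2-\frac14\int_Ku^2+\frac1{p+1}\int u^{p+1}\ge\frac12\|u\|_\E^2-C.$$
So all solutions are global and bounded. A stationary solution satisfies $\q(Q)=-\int Q^{p+1}$. It therefore vanishes whenever $L\ge0$, which is the case on $\Hb$, and on $M$ when $\delta\le1/2$. This gives $N=0$ in general, and scattering for $\delta\le1/2$.

If $\delta>1/2$, then $\mathcal V$ is negative at small multiples of an eigenfunction. It is also coercive and weakly lower semicontinuous on $\E$. A minimizer is a nonzero stationary solution, which does not scatter. This proves (i).

Suppose now that $L$ has exactly one eigenvalue, and let $Q$ be a nonzero stationary solution. By \eqref{eq:gs}, its positive and negative parts $Q_\pm$ lie in $\E$ and are orthogonal for $\q$. The equation gives $\q(Q_\pm)=-\int|Q_\pm|^{p+1}$. By \eqref{eq:Pq}, $\q$ cannot be negative definite on a plane. So $Q$ has one sign, and it is nowhere zero by the strong maximum principle.

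Let $Q$ and $Q'$ be positive stationary solutions. The operator $L+Q^{p-1}$ annihilates a positive function, so its quadratic form is nonnegative. Testing it on $Q'$ gives $\int(Q^{p-1}-Q'^{\,p-1})Q'^{\,2}\ge0$. Adding the inequality with $Q$ and $Q'$ exchanged, we get
$$\int\big(Q^{p-1}-Q'^{\,p-1}\big)\big(Q^2-Q'^{\,2}\big)\le0,$$
and hence $Q=Q'$. By Theorem \ref{thm:main}, the continuous curve $u(t)$ approaches the finite set $\{0,Q,-Q\}$ in $L^4$. It therefore converges to one of its points, and (ii) follows.\qed

\end{document}
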